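\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\MU}{\mathbf{MU}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\lci}{\mathrm{lci}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thM}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{defB}{Definition of $\B_{\J}$}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{The bordism principle for families of singular algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

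\begin{document}

\begin{abstract}
We prove the bordism principle for families of complex algebraic curves with prescribed singularities. Let $\J$ be a non-empty open class of complete intersection singularities. We show that the moduli stack of irreducible curves of genus $g$ with singularities in $\J$ approximates, as $g\to\infty$, the infinite loop space of a Thom spectrum $\B_{\J}$ built from jets of equations. This extends the Madsen--Weiss theorem to singular curves, and no plus construction is needed.

If all complete intersection singularities are allowed, then $\B_{\J}$ is $\Sigma^{-2}\MU$. So the stable homotopy groups of this moduli stack are the complex cobordism groups, and its stable integral cohomology is a polynomial ring.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi\colon X\to W$ be a family of compact complex curves. A point of $X$ is \emph{singular} if the fiber through it is not smooth there. Given a set $\J$ of singularity types, we call $\pi$ a \emph{$\J$-family} if all its singular points have types in $\J$. The fibers are algebraic, but the base $W$ is only a smooth manifold. Two $\J$-families are \emph{concordant} if they are the ends of a $\J$-family over $W\times[0,1]$.

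Let $\M_g^{\J}$ be the moduli stack of reduced irreducible projective curves of arithmetic genus $g\ge2$ with singularities in $\J$. Concordance classes of families of such curves over $W$ are the homotopy classes of maps from $W$ to $\M_g^{\J}$.

\begin{example}
For $\J=\emptyset$ we obtain surface bundles, and $\M_g^{\J}$ is the classifying space of the mapping class group. If $\J$ consists of the node, then $\M_g^{\J}$ is the locus of irreducible curves in the Deligne--Mumford compactification $\overline{\M}_g$, and a generic $\J$-family over a surface is an achiral Lefschetz fibration. Larger classes are the simple singularities, the plane curve singularities, and the class $\lci$ of all isolated complete intersection singularities of curves.
\end{example}

The \emph{bordism principle}, or \emph{b-principle}, asserts that a classification problem of this kind is solved by a cohomology theory. Sadykov \cite{Sa} proved it for smooth maps whose singularities form an open contact invariant class that contains the folds. He observed that the Mumford conjecture, proved by Madsen and Weiss \cite{MW}, is a version of the principle for maps with no singularities, and he pointed to the connection with the Deligne--Mumford compactification.

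Singularities of algebraic curves lie outside both theorems. They include no folds, and they do not form an open set of real map germs, so the h-principles used in \cite{Sa} say nothing about them. We prove that the b-principle nevertheless holds for every non-empty open class of complete intersection singularities, once the genus is large.

\subsection*{Structure of the paper}
Section~\ref{s:res} states the results. Sections~\ref{s:cl} and~\ref{s:str} treat singularity classes and their strata. Sections~\ref{s:fam} and~\ref{s:for} introduce genuine and formal families. Section~\ref{s:comp} contains two topological lemmas, which are applied to moduli of curves in sections~\ref{s:glue} and~\ref{s:proof}. Section~\ref{s:app} gives applications.

\section{Results}\label{s:res}

All singularities below are reduced complete intersection germs of curves. The class $\J$ is always \emph{open}: roughly, small deformations of a $\J$-singularity have only $\J$-singularities (Definition~\ref{d:open}). The following is the holomorphic counterpart of the spectrum of \cite{Sa}.

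\begin{defB}
Let $E_t\to BU(t)$ be the universal bundle. A point of $S_t(\J)$ consists of a fiber $E$ of $E_t$ and the Taylor series of a holomorphic germ $F\colon(\C^{t+1},0)\to(E,0)$ that is either a submersion or an equation of a singularity in $\J$. The $(2t+2)$-nd term of $\B_{\J}$ is the Thom space of the pullback of $E_t$ to $S_t(\J)$. The structure maps are induced by $F\mapsto F\times\mathrm{id}_{\C}$.
\end{defB}

We have $\pi_0\B_{\J}=\Z$, and we write $\Omega^\infty_g\B_{\J}$ for the component of $\Omega^\infty\B_{\J}$ that contains a surface of genus $g$. The Pontrjagin--Thom construction gives a map
\[
\alpha\colon\M_g^{\J}\longrightarrow\Omega^\infty_g\B_{\J}.
\]
A map is \emph{homologically $q$-connected} if its relative integral homology vanishes in degrees $\le q$.

\begin{thM}
For every $q$ there is $g_0$ such that, for every $g\ge g_0$ and every non-empty open class $\J$, the map $\alpha$ is $q$-connected. If $\J$ is a non-empty open class of plane curve singularities, then $\alpha$ is $\lfloor(2g-5)/3\rfloor$-connected for every $g\ge2$.
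\end{thM}

For the largest class the spectrum is a familiar one.

\begin{theorem}\label{t:MU}
There is an equivalence $\B_{\lci}\simeq\Sigma^{-2}\MU$. In a range of degrees that tends to infinity with $g$, the following hold.
\begin{enumerate}
\item $\pi_i\M_g^{\lci}\cong\pi_{i+2}\MU$ for $i\ge1$.
\item $H^*(\M_g^{\lci};\Z)$ is a polynomial ring on generators of even degree. The number of generators of degree $2i>0$ is the number of partitions of $i+1$.
\item Rationally, one may take as generators the classes $\pi_*(c_I(T_\pi))$, where $T_\pi$ is the virtual relative tangent bundle of the universal curve and $c_I$ runs over the Chern monomials of degree $2|I|\ge4$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\J=\emptyset$ the map $\alpha$ is only homologically highly connected. That is the theorem of Madsen and Weiss, which we use and do not reprove.
\end{remark}

\begin{remark}
Irreducibility cannot be dropped, because separating nodes make the rank of $H^2(\overline{\M}_g)$ grow with $g$. Nor does the linear range extend to $\J=\lci$; see section~\ref{s:range}.
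\end{remark}

\subsection*{Related constructions}
Eliashberg and Galatius proposed a theorem of this type for nodal curves in the report \cite{GE}. We know of no published proof, but the idea of the nodal case is theirs. Ebert and Giansiracusa \cite{EbG} used Pontrjagin--Thom maps of boundary divisors to produce large families of homology classes of $\overline{\M}_g$. In relative dimension zero, Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{EHKSY} described the infinite loop space of algebraic cobordism by finite flat complete intersection schemes. Theorem~\ref{t:MU} is a topological analogue in relative dimension one.

Classifying spaces made of jets go back to Kazarian \cite{Ka}. Adding one singularity stratum at a time, by means of a fibration over the classifying space of immersions, is the method of Sz\H{u}cs \cite{Sz} for maps of positive codimension. Combining homological stability with an induction on the number of singular points in a fiber is the method used for folds in \cite{MW} and \cite{EGM}. Here these ideas are applied to algebraic families with arbitrary complete intersection singularities, including those with continuous moduli.

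\section{Singularity classes}\label{s:cl}

Let $\Oo$ be the ring of holomorphic germs on $(\C^{t+1},0)$, let $\m$ be its maximal ideal, and put $\theta=\Oo^t$. An \emph{equation} of a curve germ with local ring $R$ is an element $F\in\m\theta$ with $\Oo/(F)\cong R$. The \emph{Tjurina number} $\tau$ is the dimension of
\[
T^1=\theta\big/\bigl(\Oo\,\partial_0F+\dots+\Oo\,\partial_tF+(F)\theta\bigr).
\]
Let $\tilde R$ be the normalization of $R$ and $\delta=\dim\tilde R/R$. The conductor has colength $2\delta$ in $\tilde R$.

Write $J^k_t$ for the space of $k$-jets of germs $(\C^{t+1},0)\to(\C^t,0)$, and $\K$ for the contact group, which is connected. We use the following standard facts; see \cite{Wa} and \cite{Lo}.
\begin{itemize}
\item[(S1)] Equations with the same $t$ define isomorphic germs if and only if they are $\K$-equivalent. A germ with $\tau\le\ell$ has an equation for each $t\ge\ell$.
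\item[(S2)] For $k\ge\ell+2$, the condition $\tau\le\ell$ is a Zariski open condition on the $k$-jet. An equation with $\tau\le\ell$ is $\K$-equivalent to every germ with the same $k$-jet, by a coordinate change tangent to the identity.
\item[(S3)] The codimension of the set of jets with $\tau>\ell$ tends to infinity with $\ell$ (Tougeron).
\item[(S4)] A versal deformation has smooth total space, and its jet map is transverse to the $\K$-orbits. So is the suspension map $J^k_t\to J^k_{t+1}$.
\item[(S5)] The miniversal deformation of a singularity has a smooth base with tangent space $T^1$. Its discriminant is a hypersurface, whose general point corresponds to a curve with one node.
\end{itemize}
The convergence in (S3) is uniform in $t$. Indeed, jets of corank $\ge e$ have codimension $e(e+1)$, and the others reduce to the case $t=e$ by (S4).

\begin{definition}\label{d:open}
For a set $\J$ of isomorphism classes of singularities, let $\J_{\le\ell}$ be the subset with $\tau\le\ell$. We call $\J$ \emph{open} if, for all $t$, $\ell$ and $k\ge\ell+2$, the submersions and the equations of germs in $\J_{\le\ell}$ form a Zariski open subset of $J^k_t$.
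\end{definition}

If $\J=\J_{\le\ell}$, we use $k$-jets in place of Taylor series in the definition of $S_t(\J)$. Increasing $k$ changes this space by an affine bundle. In general, $\B_{\J}$ is the homotopy colimit of the spectra $\B_{\J_{\le\ell}}$.

Until the end of the proof of Theorem~\ref{t:bounded} we fix $\ell\ge1$ and consider only germs with $\tau\le\ell$. On them the constructible function $\delta$ is bounded, say by $D$. We fix $k\ge2\ell+2D+2$.

\begin{lemma}\label{l:AR}
If $\sum a_iF_i\in\m^{k+1}$, then all $a_i$ lie in $\m^\ell+(F)$.
\end{lemma}
\begin{proof}
Differentiating gives $\sum_i a_i\,\partial_jF_i\in\m^kR$ for every $j$. Since $\m^\ell T^1=0$, it follows that $a_i\m^\ell R\subset\m^kR$. The ideal $\m\tilde R$ is generated by a non-zero-divisor, so $a_i\in\m^{k-\ell}\tilde R$. As $\m^{2D}\tilde R$ lies in the conductor, we get $a_i\in\m^{k-\ell-2D}R\subset\m^\ell R$.
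\end{proof}

\section{Sequence of strata}\label{s:str}

For a set $Z$ of singularity types, let $Z_t\subset J^k_t$ be the set of jets of their equations. If $Z_t$ is smooth, let $T_FZ\subset\m\theta$ be the preimage of its tangent space at $F$.

\begin{definition}
We call $Z$ a \emph{stratum of codimension $c$} if the following hold for all $t\ge\ell$.
\begin{itemize}
\item[(a)] $Z_t$ is a smooth locally closed subvariety of codimension $c+1$.
\item[(b)] The invariant $\delta$, the number $b$ of branches, and the dimensions of $R/\m^iR$ for $i\le k+1$ are constant on $Z$.
\item[(c)] For $F\in Z_t$, the elements $\partial_0F,\dots,\partial_tF$ are linearly independent in $\theta/T_FZ$.
\end{itemize}
\end{definition}

Singular jets have codimension two, so $c\ge1$. For $F\in Z_t$ put
\[
\xi_F=\theta\big/\bigl(T_FZ+\C\,\partial_0F+\dots+\C\,\partial_tF\bigr).
\]
This is a quotient of $T^1$ of dimension $c$.

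Suppose that $G(w,z)=0$ is a versal family with total space $X$. By (S4), the set $X_Z$ of points of type $Z$ is a submanifold. Its tangent space at a point with equation $F$ is the kernel of
\begin{equation}\label{e:KS}
(\beta,v)\longmapsto\partial_\beta G+\partial_vG\in\theta/T_FZ.
\end{equation}
So, given (a), condition (c) says that $X_Z$ is immersed in the base. The Kodaira--Spencer map $\beta\mapsto\partial_\beta G$ then identifies the normal space of this immersion with $\xi_F$. In particular (c) does not depend on the equation or on $t$.

\begin{lemma}\label{l:chain}
For every open class $\J=\J_{\le\ell}$ there are open classes
\[
\emptyset=\J_0\subset\J_1\subset\dots\subset\J_m=\J
\]
such that each $\J_i\setminus\J_{i-1}$ is a stratum.
\end{lemma}
\begin{proof}
By (S1) and (S4) it suffices to work with $t=\ell$. Suppose that $\J_{i-1}\ne\J$ has been constructed. Take an irreducible component of $(\J\setminus\J_{i-1})_t$ and remove the other components. The result is $\K$-invariant, and (a) and (b) hold on a dense invariant open subset $Z_t$ of it.

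Now consider the family of the zero sets of all polynomial maps $\C^{t+1}\to\C^t$ of degree $\le k$. It is versal at its points of type $Z$, and these points form a copy of $Z_t\times\C^{t+1}$. This variety maps to the base with finite fibers, because the singularities are isolated. So the map is generically an immersion, and (c) holds after we shrink $Z$. The class $\J_i=\J_{i-1}\cup Z$ is open. The process stops because $J^k_t$ is noetherian.
\end{proof}

Let $\J'\subset\J$ be open classes whose difference $Z$ is a stratum. Put $Y_t=S_t(\J)\setminus S_t(\J')$ and $Y=\operatorname{colim}Y_t$. The spaces $\xi_F$ form a complex vector bundle $\xi$ over $Y$. Let $T$ be its Thom space.

The normal bundle of $Y_t$ in $S_t(\J)$ has fiber $\m\theta/T_FZ$, and $\theta/\m\theta$ is the fiber of $E_t$. By (c), the sum of these two bundles is isomorphic to $\C^{t+1}\oplus\xi$. We obtain a cofiber sequence
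\begin{equation}\label{e:cof}
\B_{\J'}\longrightarrow\B_{\J}\longrightarrow\Sigma^\infty T.
\end{equation}

For $\J=\emptyset$, taking the kernel of $dF$ gives $S_t(\emptyset)\simeq\C P^t$. So $\B_\emptyset$ is the Madsen--Tillmann spectrum, which has $\pi_0=\Z$ and $\pi_1=0$ \cite{MT}. Since $T$ is simply connected, \eqref{e:cof} shows that $\pi_0\B_{\J}=\Z$ and $\pi_1\B_{\J}=0$ for all $\J$.

\section{Families of curves}\label{s:fam}

A \emph{holomorphic family} is a proper flat holomorphic map whose fibers are reduced local complete intersection curves. A \emph{smooth family} over a manifold $W$ is a morphism from $W$ to the differentiable stack underlying the stack of such curves. Thus it is locally pulled back from a holomorphic family along a smooth map.

For the induction we need marked points. Let $\M^{\J}_{g,n}$ be the stack of reduced irreducible projective curves of arithmetic genus $g\ge2$ with singularities in $\J$, together with $n$ distinct smooth points and a non-zero tangent vector at each. The third power of the dualizing sheaf of such a curve is very ample. Hence $\M^{\J}_{g,n}$ is the quotient of a quasi-projective scheme by a linear algebraic group. Its homotopy type is that of the Borel construction.

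We use the following fact from deformation theory \cite{DM}, \cite{Vi}.
\begin{itemize}
\item[(D)] The stack $\M^{\J}_{g,n}$ is smooth. The map from the deformation space of a marked curve to the product of the miniversal deformation spaces of its singularities is smooth.
\end{itemize}
In particular smooth curves are dense, and the stack is irreducible.

An \emph{$N$-model} of $\M^{\J}_{g,n}$ is a smooth variety $B$ with a morphism to the stack that is a fiber bundle with $N$-connected fiber. Such models exist for every $N$, by the algebraic approximation of the Borel construction \cite{To}. A smooth family over a manifold of dimension $\le N$ is pulled back from $B$. By (D), the universal curve over $B$ is versal at every point.

\section{Cobordism groups of formal families}\label{s:for}

\begin{definition}
A \emph{formal $\J$-family} over a manifold $W$ consists of a proper smooth map $\pi\colon X\to W$, a map $j\colon X\to S_t(\J)$, and a stable isomorphism
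\[
TX\oplus j^*E_t\cong\pi^*TW\oplus\C^{t+1}.
\]
\end{definition}

By the Pontrjagin--Thom construction, the cobordism classes of formal $\J$-families form the group $[W,\Omega^\infty\B_{\J}]$.

Call a smooth family $\pi\colon X\to W$ \emph{regular} if it is locally cut out in $W\times\C^m$ by equations that form a submersion. The universal curve over a model is regular, and so is its pullback along a transverse map.

A regular $\J$-family determines a formal one, as follows. For each $x\in X$ choose a germ $u_x\colon(X,x)\to(\C^{t+1},0)$ that is holomorphic along the fibers and such that $(\pi,u_x)$ is an embedding. We require $u_x$ to depend smoothly on $x$, in the sense that it is locally pulled back from a holomorphic family of germs. Local choices can be multiplied by cut-off functions of $x$ and juxtaposed. So global choices exist for large $t$, and they can be prescribed near a closed set. Two choices $u,u'$ become homotopic after stabilization, through $(u,0)$, $(u,u')$ and $(0,u')$.

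Local equations of the image of $(\pi,u_x)$ identify its normal space $E_x$ with $\C^t$. They make $E_x$ a complex vector space, and their restriction to the fiber gives a $k$-jet $F_x\colon(\C^{t+1},0)\to(E_x,0)$. Any other choice multiplies $F_x$ by a matrix that is the identity at $0$. So the $F_x$ can be chosen smoothly, and uniquely up to homotopy. Together with a classifying map for the bundle $E$, they define $j$. The exact sequence
\[
0\longrightarrow T_xX\longrightarrow T_{\pi(x)}W\oplus\C^{t+1}\longrightarrow E_x\longrightarrow0
\]
gives the stable isomorphism.

The resulting class $\alpha(X)\in[W,\Omega^\infty\B_{\J}]$ is natural under transverse pullbacks. Applying the construction compatibly to an increasing sequence of models defines
\[
\alpha\colon\M^{\J}_{g,n}\longrightarrow\Omega^\infty_g\B_{\J}.
\]
The marked points play no role in its definition.

\begin{lemma}\label{l:cut}
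Let $\Sigma$ and $\Sigma'$ be compact Riemann surfaces with identified boundary collars. Suppose that a regular family $X$ over a compact manifold $W$ contains the product family $W\times\Sigma$, and let $X'$ be obtained by replacing it with $W\times\Sigma'$. Then $\alpha(X')-\alpha(X)$ is the class of a constant map.
\end{lemma}
\begin{proof}
Choose formal structures that agree on the common part $X_0$ and are pulled back from $\Sigma$ and $\Sigma'$ on the product parts. Embed $X_0$ in $W\times(-\infty,0]\times\R^L$, as a product near its boundary. Complete this by fixed embeddings of $\Sigma$ and $\Sigma'$ in $[0,\infty)\times\R^L$.

Regard the two Pontrjagin--Thom maps as families of loops, with the first Euclidean coordinate as the loop parameter. Both begin with the same $W$-family of paths, and each ends with a path that does not depend on the point of $W$. So they differ by a fixed loop.
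\end{proof}

The induction starts from the following theorem of Madsen and Weiss \cite{MW}. The range is that of Harer stability \cite{Ha}, as improved in \cite{Bo} and \cite{RW}.

\begin{theorem}\label{t:MW}
For $g\ge2$ and $n\ge0$, the map $\alpha\colon\M^{\emptyset}_{g,n}\to\Omega^\infty_g\B_\emptyset$ induces an isomorphism on integral homology in degrees $\le(2g-2)/3$.
\end{theorem}

\section{Two comparison lemmas}\label{s:comp}

The first lemma lets us pass from fibers to homotopy fibers without proving local triviality. It is what handles singularities with moduli.

\begin{lemma}\label{l:sub}
Let $p\colon P\to V$ be a submersion of manifolds, and let $f$ be a map from $P$ to a countable CW complex $\Phi$. If $f$ is homologically $d$-connected on every fiber of $p$, then it is homologically $d$-connected on every homotopy fiber of $p$.
\end{lemma}
\begin{proof}
Replace $\Phi$ by an open manifold that is homotopy equivalent to a high-dimensional skeleton, and make $f$ smooth.

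Suppose first that $V=\R^m$. The map $(p,f)\colon P\to V\times\Phi$ induces a map
\[
Rp_!\,\omega_P\longrightarrow R\,\mathrm{pr}_!\,\omega_{V\times\Phi}
\]
of complexes of sheaves on $V$, where $\omega$ is the dualizing complex \cite{KS}. Both projections to $V$ are submersions. So, by base change, the map of stalks at $y$ is $C_*(p^{-1}y)\to C_*(\Phi)$ shifted by $m$. The cone therefore has cohomology sheaves in degrees $\le-d-1-m$. Since $R\Gamma_c(V,-)$ has cohomological dimension $m$, the compactly supported cohomology of the cone lies in degrees $\le-d-1$. This says that $f\colon P\to\Phi$ is homologically $d$-connected.

In general, let $\Pi\to V$ be a based path fibration and take a good cover of $V$. Over each non-empty finite intersection $O$ of members of the cover, the map $P\times_V\Pi\to\Pi\times\Phi$ is equivalent to $p^{-1}(O)\times\Omega V\to\Omega V\times\Phi$. This is homologically $d$-connected by the first case. The Mayer--Vietoris spectral sequence finishes the proof, as $\Pi$ is contractible.
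\end{proof}

For the second lemma, let $\xi\to Y$ be a complex vector bundle of rank $c\ge1$ with Thom space $T$, and let $QT=\Omega^\infty\Sigma^\infty T$. Let $\iota\colon S\to B$ be a proper self-transverse immersion, with a bundle map from its normal bundle to $\xi$.

Write $B_r$ for the set of points with exactly $r$ preimages. The normal bundle $N_r$ of $B_r$ is pulled back from the bundle
\[
\xi_r=\xi^r\times_{\Sigma_r}E\Sigma_r\quad\text{over}\quad Y^{(r)}=Y^r\times_{\Sigma_r}E\Sigma_r.
\]
Let $N_r^\circ$ and $\xi_r^\circ$ be the subsets of vectors whose $r$ components are all non-zero. A tubular neighborhood adapted to the sheets of $\iota$ gives the \emph{push-off} map $N_r^\circ\to B_0$. The immersion has a Pontrjagin--Thom class $(B,B_0)\to(QT,*)$ in the homotopy category of pairs.

\begin{lemma}\label{l:imm}
Let $\mathcal E\to QT$ be a fibration with fiber $\Phi$, and let $\alpha\colon(B,B_0)\to(\mathcal E,\Phi)$ lift the Pontrjagin--Thom class of $\iota$. Suppose that, for each $r\ge0$, the composition
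\[
N_r^\circ\longrightarrow B_0\stackrel{\alpha}\longrightarrow\Phi
\]
is homologically $(d-2cr)$-connected on every homotopy fiber of $N_r^\circ\to\xi_r^\circ$. Then $\alpha\colon B\to\mathcal E$ is homologically $d$-connected.
\end{lemma}
\begin{proof}
Let $C$ be the space of finite configurations in $\R^\infty$ with labels in $T$, where a point disappears when its label is the base point. Since $T$ is connected, $C\simeq QT$ \cite{Se}. Let $C_r$ consist of the configurations with exactly $r$ labels on the zero section.

Pushing the other labels to the base point shows that $C_r\simeq Y^{(r)}$. In particular $C_0$ is contractible. The sets $C_{\le r}=C_0\cup\dots\cup C_r$ are open. The configurations in which $r$ labels are strictly closer to the zero section than all the others form a tubular neighborhood of $C_r$ in $C_{\le r}$. It is isomorphic to the pullback of $\xi_r$, and its part corresponding to $\xi_r^\circ$ lies in $C_0$.

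Lift $\iota$ to an embedding in $B\times\R^\infty$ and choose a thin tubular neighborhood of $\iota$. Recording the nearby sheets and their normal coordinates defines a map $\psi\colon B\to C$. It is transverse to each $C_r$, and $\psi^{-1}(C_r)=B_r$. The map $\psi\colon(B,B_0)\to(C,C_0)$ represents the Pontrjagin--Thom class \cite{KoS}. We may therefore regard $\mathcal E$ as a fibration over $C$ and $\alpha$ as a lift of $\psi$, whose restriction $B_0\to\mathcal E|C_0\simeq\Phi$ is the given map.

Put $\mathcal E_r=\mathcal E|C_r$. We compare the homotopy fibers of $B_r$ and $\mathcal E_r$ over $C_r$. They do not change when both spaces are pulled back to $\xi_r^\circ$. Radial transport in the tubular neighborhoods identifies the pulled back map with
\[
N_r^\circ\longrightarrow\mathcal E|\xi_r^\circ\simeq\xi_r^\circ\times\Phi.
\]
So the map of homotopy fibers is the one in the hypothesis. By the Serre spectral sequence, $B_r\to\mathcal E_r$ is homologically $(d-2cr)$-connected.

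Excision and the Thom isomorphism identify the map
\[
H_i(B_{\le r},B_{\le r-1})\longrightarrow H_i(\mathcal E_{\le r},\mathcal E_{\le r-1})
\]
with $H_{i-2cr}(B_r)\to H_{i-2cr}(\mathcal E_r)$. Induction on $r$ gives $H_i(\mathcal E_{\le r},B_{\le r})=0$ for $i\le d$. It remains to take the union over $r$.
\end{proof}

\section{Gluing argument}\label{s:glue}

Let $\J'\subset\J$ be open classes whose difference $Z$ is a stratum, with invariants $c$, $\delta$ and $b$. Let $X\to B$ be the universal curve over an $N$-model of $\M^{\J}_{g,n}$, where $N$ will be taken large.

The set $X_Z$ is closed in $X$, so $\iota\colon X_Z\to B$ is a proper immersion. It is self-transverse by (D). The open set $B_0$ is a model of $\M^{\J'}_{g,n}$. The map $j$ of section~\ref{s:for} is transverse to $Y$ and has $j^{-1}(Y)=X_Z$, because modulo the tangent spaces to the $\K$-orbits its differential is given by \eqref{e:KS}. For the same reason, the resulting stable identification of the normal bundle of $\iota$ with $j^*\xi$ is the Kodaira--Spencer map.

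Thus we are in the situation of Lemma~\ref{l:imm}. The fibration is
\[
\Phi=\Omega^\infty_g\B_{\J'}\longrightarrow\mathcal E=\Omega^\infty_g\B_{\J}\longrightarrow QT,
\]
which comes from \eqref{e:cof}, and $\alpha|B_0$ is the Pontrjagin--Thom map for $\J'$. The following proposition verifies the hypothesis of that lemma.

\begin{proposition}\label{p:glue}
Let $r\ge1$ and $g'=g-r\delta\ge2$. Suppose that
\[
\alpha\colon\M'=\M^{\J'}_{g',\,n+rb}\longrightarrow\Omega^\infty_{g'}\B_{\J'}
\]
is homologically $d$-connected. If $N$ is large enough, then $N_r^\circ\to\Phi$ is homologically $d$-connected on every homotopy fiber of $N_r^\circ\to\xi_r^\circ$.
\end{proposition}

\begin{proof}
We replace the map $N_r^\circ\to\xi_r^\circ$ by a submersion, identify the fibers of the submersion with $\M'$, and then identify the map to $\Phi$ on each fiber.

Let $\tilde B_r\to B_r$ be the covering given by the orderings $x_1,\dots,x_r$ of the points of type $Z$. Let $\tilde N^\circ$ be the pullback of $N_r^\circ$ to it. The homotopy fibers in question are those of $\tilde N^\circ\to(\xi\setminus0)^r$.

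Fix $t\ge\ell$ and $L\ge t$. A \emph{presentation} of a germ with local ring $R$ is a triple $(u,E,F)$ of the following kind:
\begin{itemize}
\item $u\colon\Oo/\m^{k+1}\to R/\m^{k+1}R$ is a surjection of algebras;
\item $E$ is a $t$-plane in $\C^L$;
\item $F\colon(\C^{t+1},0)\to(E,0)$ is a $k$-jet whose components generate $\ker u$.
\end{itemize}
Let $P$ be the space of points of $\tilde B_r$ together with a presentation at each $x_i$. Let $Y_{t,L}\subset Y_t$ be the part over the Grassmannian of $t$-planes in $\C^L$. Remembering only the pairs $(E,F)$ defines
\[
p\colon P\longrightarrow(Y_{t,L})^r.
\]

\begin{lemma}\label{l:pres}
The projection $P\to\tilde B_r$ is a smooth fiber bundle, whose fiber is highly connected for $L\gg t\gg0$. The map $p$ is a submersion. The Kodaira--Spencer map identifies the pullback of $N_r$ to $P$ with $p^*\xi^r$.
\end{lemma}
\begin{proof}
By condition (b), the algebras $R/\m^iR$ at $x_1,\dots,x_r$ form vector bundles over $\tilde B_r$. So the possible $u$ form a fiber bundle. Its fiber is homotopy equivalent to the space of surjections from $\C^{t+1}$ onto the cotangent space of the germ. By Lemma~\ref{l:AR}, the ideal $\ker u$ has exactly $t$ minimal generators. So the possible $(E,F)$ form a further bundle, whose fiber is homotopy equivalent to the Stiefel manifold of $t$-frames in $\C^L$. This proves the first assertion.

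Let $F_s$ be a holomorphic arc in $Z_t$ that starts at the jet of a given presentation. Lift the presentation to an embedding of the germ with an equation $\tilde F$. By (S2), $\tilde F+F_s-F_0$ is a deformation whose members have type $Z$ at the origin. By (D), such deformations at $x_1,\dots,x_r$ extend to a deformation of the curve. This lifts the arc to $P$. The planes $E$ can be varied freely, so $p$ is a submersion.

For the last assertion we check that the identification of $T^1$ with a quotient of $\theta$ does not depend on the lift of the presentation. Two lifts differ by a coordinate change that is the identity modulo $\m^{k+1}$, and by a matrix $M$ with $(M-1)\tilde F\in\m^{k+1}\theta$. By Lemma~\ref{l:AR} the entries of $M-1$ lie in $\m^\ell+(\tilde F)$. So both act trivially on $T^1$.
\end{proof}

Let $P^\circ$ be the pullback of $\tilde N^\circ$ to $P$. It submerses onto $(\xi\setminus0)^r$ restricted to $(Y_{t,L})^r$, with the same fibers as $p$. In the colimit over $t$ and $L$, the projection $P^\circ\to\tilde N^\circ$ is a weak equivalence, and the formal structure chosen in section~\ref{s:for} is a section of it. Homotopy fibers and homology commute with this colimit. By Lemma~\ref{l:sub}, it therefore suffices to prove the following statement.
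\begin{itemize}
\item[$(*)$] For all $y\in(Y_{t,L})^r$ and $e=(e_1,\dots,e_r)\in(\xi\setminus0)^r$ over $y$, the push-off along $e$ followed by $\alpha$ is a homologically $d$-connected map $p^{-1}(y)\to\Phi$.
\end{itemize}
For fixed $y$ the set of such $e$ is connected, so we need to consider only one of them.

Let $A_1,\dots,A_r$ be the germs defined by the polynomial representatives of the jets in $y$, and let $R_i$ be their complete local rings. The fiber $p^{-1}(y)$ is the pullback along $B\to\M^{\J}_{g,n}$ of a smooth stack $\mathcal P$. An object of $\mathcal P$ is a marked curve whose points of type $Z$ are $x_1,\dots,x_r$, together with isomorphisms of their $k$-th infinitesimal neighborhoods with $\operatorname{Spec}R_i/\m^{k+1}R_i$.

Fix identifications $\tilde R_i=\prod_{a=1}^b\C[[z_a]]$ by convergent coordinates, and let $\mathfrak r$ denote the radical of $\tilde R_i$. Choose $h$ with $\mathfrak r^h\subset\m^{k+1}R_i$ for all $i$. Let $\M^h$ be the stack of objects of $\M'$ together with a local coordinate modulo $h$-th powers at each of the last $rb$ marked points, taking the value $1$ on the given tangent vector. It is an iterated affine bundle over $\M'$.

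The coordinates identify $R_i$ with a subring of the product of the complete local rings at $b$ of the marked points. Keeping only the functions that lie in these subrings pinches the marked points to singularities $A_1,\dots,A_r$. This defines a morphism $\mu\colon\M^h\to\mathcal P$.

\begin{lemma}\label{l:pinch}
The morphism $\mu$ is a weak homotopy equivalence.
\end{lemma}
\begin{proof}
Let $G$ be the product of the automorphism groups of the algebras $R_i/\m^{k+1}R_i$. Let $H$ be the product of the groups of automorphisms of $\tilde R_i/\mathfrak r^h$ that preserve $R_i/\mathfrak r^h$. Then $H$ acts on $\M^h$ by changing the coordinates, and there is a homomorphism $H\to G$. We show that $[G/H]$ is contractible, treating one factor at a time.

The elements $z_a^{2\delta}$ and $z_a^{2\delta+1}$ lie in the conductor. An element of the kernel of $H\to G$ fixes them modulo $\mathfrak r^{k+1}$. Since $k\ge2\delta+1$, it fixes each branch and fixes $z_a$ modulo $z_a^2$. So the kernel is unipotent.

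Let $F$ be an equation of $A_i$. An element of $G$ lifts to a coordinate change $\varphi$ of $(\C^{t+1},0)$. By Lemma~\ref{l:AR}, we have $F\circ\varphi\equiv MF$ modulo $\m^{k+1}$ for an invertible matrix $M$. By (S2) we can correct $\varphi$, without changing its linear part, so that it preserves $(F)$. Thus $G$ is the product of the image of $H$ and the unipotent normal subgroup that acts trivially on the cotangent spaces. Hence the quotient of $G$ by the image of $H$ is an affine space, and $[G/H]$ is contractible.

It follows that the inclusion $\M^h\to[(\M^h\times G)/H]$ is a weak equivalence, and that its target is smooth and irreducible. The morphism $\mu$ extends to
\[
[(\M^h\times G)/H]\longrightarrow\mathcal P,
\]
with $G$ changing the isomorphisms of infinitesimal neighborhoods. By (S2), the germ at $x_i$ of any object of $\mathcal P$ is isomorphic to $A_i$. Normalizing at $x_1,\dots,x_r$ therefore shows that the extension is bijective on isomorphism classes of objects and on automorphism groups. Since $\mathcal P$ is smooth, the extension is an isomorphism by Zariski's main theorem.
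\end{proof}

We now prove $(*)$. Take a $(d+1)$-model of $\M'$, and let $\Lambda$ be a compact submanifold of codimension zero that is a deformation retract of it. Let $X'\to\Lambda$ be the universal curve. We assume $N>\dim\Lambda+d+2$. Note that $\Lambda$ does not depend on $y$, $t$ or $L$.

Choose holomorphic coordinates around the last $rb$ marked points of $X'$ that depend smoothly on the point of $\Lambda$ and take the value $1$ on the tangent vectors. They are obtained by averaging local holomorphic choices with a partition of unity. Since $\Lambda$ is compact, for some radius they define a product subfamily $\Lambda\times(\text{$rb$ discs})$ of $X'$. We take the discs disjoint from the other marked points.

By (S5), a general line in the miniversal base of $A_i$ gives a smoothing $A_{i,s}$ whose Kodaira--Spencer class $e_i\in\xi$ is non-zero. Choose a small representative of $A_i$. For $s$ in a small disc $\Delta$, the smoothing is holomorphically trivial along an annulus in each branch. Remove the inner parts of the $rb$ discs from $X'$ and glue in the curves $A_{i,s}$ along these annuli.

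The result is a smooth family over $\Lambda\times\Delta$. Indeed, the construction is holomorphic in the point of $\Lambda$, in $s$, and in the values of the partition of unity. Its fibers are irreducible of arithmetic genus $g$. So it is pulled back from $B$ along a smooth map
\[
\gamma\colon\Lambda\times\Delta\longrightarrow B.
\]

At $s=0$ the construction is pinching. By Lemma~\ref{l:pinch}, it lifts $\gamma(-,0)$ to a $(d+1)$-connected map $\Lambda\to p^{-1}(y)$. In the trivialization of $N_r$ given by Lemma~\ref{l:pres}, the normal derivative of $\gamma$ at $s=0$ is the constant vector $e=(e_1,\dots,e_r)$. Hence, on $\Lambda$, the push-off along $e$ is homotopic in $B_0$ to $\gamma(-,s)$ for small $s>0$.

The family classified by $\gamma(-,s)$ is obtained from $X'$ by replacing a product family of discs with a product family of smooth Milnor fibers. By Lemma~\ref{l:cut}, its class in $[\Lambda,\Omega^\infty\B_{\J'}]$ is $\alpha(X')$ plus a constant. Adding a constant is an equivalence $\Omega^\infty_{g'}\B_{\J'}\to\Phi$, and $\alpha(X')$ is homologically $d$-connected by hypothesis. So the composition $\Lambda\to p^{-1}(y)\to\Phi$ is homologically $d$-connected. This proves $(*)$ and the proposition.
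\end{proof}

\section{Proof of the bordism principle}\label{s:proof}

\begin{theorem}\label{t:bounded}
Let $\J=\J_{\le\ell}$ be an open class, filtered as in Lemma~\ref{l:chain}. Let $0<\lambda\le2/3$ be such that $\lambda\delta\le2c$ for each of the strata, and put
\[
d(g)=\lfloor\lambda(g-1)\rfloor-1.
\]
Then $\alpha\colon\M^{\J}_{g,n}\to\Omega^\infty_g\B_{\J}$ is homologically $d(g)$-connected for all $g\ge2$ and $n\ge0$.
\end{theorem}
\begin{proof}
We use induction along the filtration. For $\J_0=\emptyset$ the assertion follows from Theorem~\ref{t:MW}. Suppose that it holds for $\J'=\J_{i-1}$, and apply Lemma~\ref{l:imm} to a model of $\M^{\J_i}_{g,n}$ as in section~\ref{s:glue}. Since $\lambda\delta\le2c$, we have
\[
d(g-r\delta)\ge d(g)-2cr.
\]
So it suffices to verify the hypothesis of the lemma with $d(g-r\delta)$ in place of $d(g)-2cr$.

For $r=0$ this is the induction hypothesis. If $r\ge1$ and $g-r\delta\ge2$, it follows from the induction hypothesis and Proposition~\ref{p:glue}. There are only finitely many such $r$, so one $N$ serves for all of them. If $g-r\delta\le1$, then $d(g-r\delta)\le-1$ and there is nothing to check.
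\end{proof}

\begin{proof}[Proof of the Main Theorem]
Suppose that the jets with $\tau>\ell$ have codimension at least $\kappa$. By (D) and (S4), the curves with such a point have codimension at least $\kappa-1$ in $\M^{\J}_g$. Hence both maps
\[
\M_g^{\J_{\le\ell}}\longrightarrow\M_g^{\J},\qquad
\Omega^\infty_g\B_{\J_{\le\ell}}\longrightarrow\Omega^\infty_g\B_{\J}
\]
are $(2\kappa-3)$-connected. By (S3) we can choose $\ell$, depending only on $q$, so that they are $(q+1)$-connected. Theorem~\ref{t:bounded} applies to $\J_{\le\ell}$ with $\lambda=\min(2/3,\,2/D)$. So $\alpha$ is homologically $q$-connected once $g$ exceeds a bound that depends only on $q$.

For a plane curve singularity, the $\delta$-constant locus in the miniversal base has codimension $\delta$ \cite{DH}. So $c\ge\delta$ for every stratum, and we may take $\lambda=2/3$ for every $\ell$. Then $d(g)=\lfloor(2g-5)/3\rfloor$.

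It remains to pass from homology to homotopy. We saw in section~\ref{s:str} that $\Omega^\infty_g\B_{\J}$ is simply connected. The stack $\M_g^{\J}$ is smooth and contains $\M_g^\emptyset$ as a dense Zariski open subset. So its fundamental group is a quotient of the mapping class group. A non-empty open class contains the node, by (S5). A small loop around the divisor of irreducible nodal curves represents the Dehn twist about a non-separating curve, and it is null-homotopic in $\M_g^{\J}$. The conjugates of this twist generate the mapping class group. Hence $\M_g^{\J}$ is simply connected, and the Whitehead theorem completes the proof.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Complex cobordism}

\begin{proof}[Proof of Theorem~\ref{t:MU}]
The space of all jets is a vector bundle over $BU(t)$. By (S3), the inclusion of $S_t(\lci_{\le\ell})$ in it becomes highly connected as $\ell$ grows. So the $(2t+2)$-nd term of $\B_{\lci}$ is equivalent to $MU(t)$, and $\B_{\lci}\simeq\Sigma^{-2}\MU$. The Main Theorem gives (1).

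By a theorem of Wilson \cite{Wi}, \cite{RaW}, the integral cohomology of the identity component of $\Omega^\infty\Sigma^{2m}\MU$ is a polynomial ring on generators of even degree, for every $m\in\Z$. The number of generators in each degree is the rank of the corresponding homotopy group. This gives (2).

The rational cohomology of a component of an infinite loop space of finite type is freely generated by the cohomology of its spectrum in positive degrees. The Thom isomorphism and the Pontrjagin--Thom description of the Gysin map then give (3).
\end{proof}

\subsection{Classification of families}

The Main Theorem gives the b-principle in the form considered in \cite{Sa}.

\begin{corollary}\label{c:b}
Let $\J$ be a non-empty open class, and let $g$ be large compared with the dimension of a manifold $W$. Then the concordance classes of smooth $\J$-families of irreducible curves of genus $g$ over $W$ correspond bijectively to $[W,\Omega^\infty_g\B_{\J}]$. For $\J=\lci$, this is the set of classes in $\MU^{-2}(W)$ whose fiber over each point has Todd genus $1-g$.
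\end{corollary}

For example, let $i\ge1$ and let $g$ be large. Then every complex cobordism class of dimension $2i+2$ is represented by the total space of a regular family of irreducible algebraic curves of genus $g$ over $S^{2i}$. The family is unique up to concordance.

We also obtain a complete obstruction to removing singularities. Let $\emptyset\ne\J'\subset\J$ be open classes, and let $g$ be large compared with $\dim W$. By Corollary~\ref{c:b}, a $\J$-family of irreducible curves of genus $g$ over $W$ is concordant to a $\J'$-family if and only if its class in $[W,\Omega^\infty(\B_{\J}/\B_{\J'})]$ vanishes.

\subsection{The Deligne--Mumford compactification}

Let $\J$ consist of the node. The construction of $\alpha$ does not use irreducibility, so $\alpha$ extends over the stack $\overline{\M}_g$. Its restriction to the open substack $\M_g^{\J}$ is highly connected, which gives the following.

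\begin{corollary}
For $0<i<\lfloor(2g-5)/3\rfloor$, the map $\overline{\M}_g\to\Omega^\infty_g\B_{\J}$ is split surjective on $\pi_i$ and on $H_i(-;\Z)$.
\end{corollary}

\subsection{The stable range}\label{s:range}

For $\J=\lci$ the connectivity of $\alpha$ is $O(\log^2g)$, so no linear range exists. To see this, consider the Thom--Porteous class of the jets of corank $\ge e$. It is a non-zero element of $H^{2e(e+1)}(BU;\mathbb Q)$, and so it defines a non-zero class of degree $2e(e+1)-2$ on $\Omega^\infty_g\B_{\lci}$.

A complete intersection germ of corank $\ge e$ has multiplicity at least $2^e$, and hence $\delta\ge2^e-1$. It cannot occur on an irreducible curve of genus $g<2^e-1$. For such $g$ the class pulls back to zero on $\M_g^{\lci}$, and so $\alpha$ is not $(2e(e+1)-2)$-connected.

\end{document}
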